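\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Corollary}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\eps{\varepsilon}\def\sm{\setminus}

\title[Singular Milnor Numbers and Topological Triviality]
{Singular Milnor Numbers and Nonisolated Matrix Singularities: Topological Triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a holomorphic family of finitely determined symmetric, general or skew-symmetric $m\times m$ matrix singularities is topologically trivial if and only if its singular Milnor number is constant. The number of variables is arbitrary, and so is $m$, except that it is even in the skew-symmetric case. The result follows from a L\^e--Ramanujam theorem, with no excluded dimension, for nonlinear sections of an arbitrary complex analytic Whitney stratification. This theorem also applies to rectangular matrices. In particular, the invariants which Damon and Pike computed for $2\times3$ Cohen--Macaulay surfaces and 3--folds decide the topological triviality of good families.
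\end{abstract}
\maketitle

\section*{Introduction}

Let $\cM$ be the space of symmetric, general or skew-symmetric $m\times m$ matrices, with $m$ even in the last case. The determinant or Pfaffian defines a hypersurface $\cV\subset\cM$, stratified by rank. A germ $f\colon\C^n,0\to\cM,0$ is finitely determined when it is transverse to the strata off $0$. Even then the matrix singularity $f^{-1}(\cV)$ is usually nonisolated and has many strata. A transverse perturbation of $f$ replaces it by the ``singular Milnor fiber'', which is a bouquet of $\mu_{\cV}(f)$ spheres \cite{DM,D2}. Damon and Pike \cite{DP} computed this singular Milnor number for small matrices using towers of free divisors. They also computed the corresponding Euler characteristic for $2\times3$ matrices. In this paper we determine what these numbers control.

The model is the theorem of L\^e and Ramanujam \cite{LR}, with the refinements of Timourian \cite{Ti} and King \cite{Ki}: a $\mu$--constant family of isolated hypersurface singularities of dimension $\ne2$ is topologically trivial. Surfaces in $\C^3$ were settled only in the recent preprint \cite{OA}. Constancy of the topological type was proved for ICIS by Parameswaran \cite{Pa}, and for isolated determinantal singularities by Nu\~no-Ballesteros, Or\'efice-Okamoto and Tomazella \cite{NOT}, again away from dimension two. For nonisolated singularities there are the theorems of Fern\'andez de Bobadilla \cite{FB1,FB2}, on deformations relative to a fixed ideal and on one-dimensional critical sets. For nonlinear sections there are Damon's sufficient conditions in terms of weights and filtrations \cite{D1}.

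Our main result is that for every family $f_t$ of finitely determined matrix singularities,
\[
 \mu_{\cV}(f_t)\ \text{is constant}\quad\Longleftrightarrow\quad f_t\ \text{is topologically trivial}
\]
(Theorem \ref{ThmMat}). The trivialization is ambient and preserves every rank locus. Thus one integer controls all of the strata at once.

We deduce this from a theorem on nonlinear sections of any Whitney stratification. Call a family \emph{good} if no unstable points split off from the origin. A good family is topologically trivial if and only if the singular vanishing Euler characteristics of the closures of all strata are constant (Theorem \ref{ThmGen}). To pass from these invariants to $\mu_{\cV}$ alone, we show that their jumps are dimensions of the values of an exact functor on perverse sheaves. We then use Raicu's description \cite{Ra} of the $D$--modules generated by powers of the determinant.

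The strata of dimension two need the most work. For them we apply Langer's inequality to the extra components of a semistable minimal model. This idea is due to \cite{OA}, where it is combined with results special to Gorenstein surfaces and to hypersurfaces. Our surfaces carry boundary curves, need not be $\Q$--Gorenstein, and are not known in advance to have normal limits. The rest of the argument is therefore different, and we do not use the theorem of \cite{OA}. That theorem also preserves the values of the defining function, which we do not claim here.

\section{Outline of the method}\label{S:outline}

\subsection{Families of Nonlinear Sections}
Let $\cS$ be a complex analytic Whitney stratification of a neighborhood of $0\in\C^N$. We restrict it to a small open ball $D$ of radius $\delta$, in which all spheres about $0$ are transverse to the strata. We replace the strata by their connected components, so that their closures are irreducible at $0$. Fix $n\ge1$ and put $k(S)=n-\operatorname{codim}S$.

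Let $f\colon\C^n,0\to\C^N,0$ be transverse to $\cS$ off $0$. A \emph{Milnor ball} for $f$ is a sufficiently small closed ball $B$ about $0$. In particular, all spheres about $0$ in $B$ are transverse to the $f^{-1}(S)$. A \emph{stabilization} is a holomorphic map $g$, close to $f$ on a neighborhood of $B$, which is transverse to $\cS$. We write
\[
 M_S(f)=B\cap g^{-1}(S),\qquad \chi_S(f)=\chi(M_S(f)).
\]
These numbers are independent of the choices. The singular vanishing Euler characteristic of \cite{DP} is
$\tilde\chi_{\overline S}=\sum_{S'\subset\overline S}\chi_{S'}-1$.
Hence the $\chi_S$ and the $\tilde\chi_{\overline S}$ determine each other.

\begin{Definition}
A \emph{family} is a holomorphic germ $(x,t)\mapsto f_t(x)$ on $\C^n\times\C,0$ such that $f_t(0)=0$ and $f_0$ is transverse to $\cS$ off $0$. For small $t$, the map $f_t$ fails to be transverse at only finitely many points of a Milnor ball for $f_0$. The family is \emph{good} if there is no such point other than $0$. It is \emph{topologically trivial} if there is a germ of a homeomorphism $(x,t)\mapsto(\varphi_t(x),t)$ with $\varphi_0=\mathrm{id}$, $\varphi_t(0)=0$, and
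\[
 \varphi_t\big(f_0^{-1}(S)\big)=f_t^{-1}(S)\qquad\text{for all }S\in\cS .
\]
\end{Definition}

\begin{Thm}\label{ThmGen}
For any $\cS$ and any $n$, a good family is topologically trivial if and only if $\chi_S(f_t)$ is constant for every $S\in\cS$.
\end{Thm}

\begin{Thm}\label{ThmMat}
Let $\cM$ be the space of symmetric, general, or skew-symmetric ($m$ even) $m\times m$ matrices, stratified by rank. A family $f_t\colon\C^n,0\to\cM,0$ is topologically trivial if and only if $\mu_{\cV}(f_t)$ is constant. Either condition implies that the family is good.
\end{Thm}

\subsection{The Vanishing Cobordism}
Let $B$ be a Milnor ball of radius $\eps$ for $f_0$. We take $t$ in a small closed disk $\Delta$, so that spheres of radii in $[\eps/2,\eps]$ are transverse to the $f_t^{-1}(S)$. For $t\ne0$, let $B'\subset B$ be a Milnor ball for $f_t$, and put
\[
 W_S=f_t^{-1}(S)\cap(B\sm\operatorname{int}B'),\qquad L_S=f_t^{-1}(S)\cap\partial B' .
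\]
A transverse map $g$ very close to $f_t$ stabilizes both $f_0$ on $B$ and $f_t$ on $B'$. For a good family this gives
\begin{equation}\label{EqGlue}
 M_S(f_0)\ \cong\ M_S(f_t)\cup_{L_S}W_S .
\end{equation}

Theorem \ref{ThmGen} is proved in three stages.
\begin{itemize}
\item In \S\ref{S:conn} we show that $(W_S,L_S)$ has no homology below the middle dimension.
\item In \S\ref{S:surf} we prove an equisingularity theorem for surfaces with boundary curves, which applies when $k(S)=2$.
\item In \S\ref{S:engulf} we compress the ball toward $0$ one stratum at a time, and assemble these compressions into a trivialization.
\end{itemize}
Theorem \ref{ThmMat} is proved in \S\ref{S:mat}.

\section{Connectivity of Singular Milnor Fibers}\label{S:conn}

We use two facts from stratified Morse theory on complex analytic spaces (\cite[Part II]{GM}, \cite{Sc}). Suppose that a sublevel set passes a Morse point of tangential index $\lambda$ on a stratum of complex dimension $d'$.
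\begin{itemize}
\item[(M1)] Its intersection with a stratum of dimension $d$ changes by a $(\lambda+d-d'-1)$--connected inclusion.
\item[(M2)] The relative cohomology with coefficients in a perverse sheaf is concentrated in degree $\lambda-d'$.
\end{itemize}

\begin{Lemma}\label{LemLef}
Let $g$ be a stabilization of $f$ on $B$. Let $S$ be a stratum with $k=k(S)\ge0$, and let $P$ be an $\cS$--constructible perverse sheaf on $D$.
\begin{enumerate}
\item The map $g\colon M_S(f)\to S$ is $k$--connected.
\item The pair $(M_S(f),M_S(f)\cap\partial B)$ is $(k-1)$--connected.
\item The map $H^j(D;P)\to H^j(B;g^*P)$ is bijective for $j<n-N$ and injective for $j=n-N$.
\item $H^j(B,B';g^*P)=0$ for $j>n-N$, if $B'$ is a smaller concentric ball or is empty.
\end{enumerate}
\end{Lemma}

\begin{proof}
Morse approximations of $-|x|^2$ have $\lambda\ge d'$, and those of $|x|^2$ have $\lambda\le d'$. Since $g^*P[n-N]$ is perverse, this gives (2) and (4).

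For (1) and (3), consider $\psi(x,y)=|g(x)-y|^2$ on $B\times D$, with the strata $B\times S'$. By Thom's isotopy lemma, $\{\psi\le\eta\}$ is, for small $\eta$, the stratified product of the graph of $g$ and a ball. Since $g(B)$ is very near $0$, the set $\{\psi\le\delta^2/4\}$ is the stratified product of $B$ and a ball about $0$ in $D$. We must compare these two sublevel sets.

Consider a point of $\partial B\times S'$ with $0<\psi\le\delta^2/4$. There the differential of $\psi$ along $\C^n\times S'$ is not a nonpositive multiple of $d|x|^2$. For $f$ in place of $g$, this follows from the curve selection lemma near $y=0$, and from the choice of $D$ elsewhere. It persists for $g$ by compactness, because near $\psi=0$ the map $g(x)-y$ is a submersion on the strata of $\partial B\times D$. So along the boundary one can decrease $\psi$ and $|x|$ together, and the boundary contributes no Morse data.

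The Levi form of $\log\psi$ vanishes on a subspace of codimension at most $N-1$. Subtract a small multiple of $|x|^2+|y|^2$ from $\log\psi$ and take a Morse approximation. Its critical points satisfy $\lambda\ge d'-N+1$. Now (M1), with $d=n+\dim S$, gives (1). Applying (M2) to the perverse sheaf $\mathrm{pr}_2^*P[n]$ gives (3).
\end{proof}

\begin{Proposition}\label{PropCob}
Suppose that the family is good and all $\chi_S(f_t)$ are constant. Let $k=k(S)$. Then $\chi(W_S,L_S)=0$, and the following hold.
\begin{enumerate}
\item If $k\le0$, then $W_S$ is empty.
\item If $k=1$, then $W_S$ is a union of annuli joining $\partial B'$ to $\partial B$.
\item If $k\ge2$, then $W_S$ and $L_S$ are connected and $H_j(W_S,L_S;\Z)=0$ for $j<k$.
\item If $k\ge3$, then $(W_S,L_S)$ is $(k-1)$--connected.
\end{enumerate}
\end{Proposition}

\begin{proof}
The Euler characteristic vanishes by \eqref{EqGlue}, and (1) follows. By Lemma \ref{LemLef}(1), both $M_S(f_t)$ and $M_S(f_0)$ map $k$--connectedly to $S$. Hence $(M_S(f_0),M_S(f_t))$ is $(k-1)$--connected, and for $k\ge1$ both spaces are nonempty and connected.

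If $k=1$, then $W_S$ is compact by (1). Each component meets $\partial B'$ by connectedness and meets $\partial B$ by the maximum principle. So each has $\chi\le0$, and all are annuli.

If $k\ge2$, then $L_S$ is connected by Lemma \ref{LemLef}(2). Hence $W_S$ is connected, and excision gives (3). If $k\ge3$, the same lemma and van Kampen's theorem show that all four spaces in \eqref{EqGlue} have the same fundamental group. Excision in the universal cover gives (4).
\end{proof}

\section{Families of Surfaces with Boundary Curves}\label{S:surf}

Let $\cX,o$ be a normal threefold germ with a finite map $(x,t)\colon\cX\to\C^n\times\Delta$, such that $\sigma=\{x=0\}$ is a section of $t$. Let $\cC$ be a reduced divisor, possibly empty, whose components contain $\sigma$. We assume that $\cX\sm\sigma$ and $\cC\sm\sigma$ are smooth over $\Delta$.

We use a Milnor representative $|x|\le\eps$, with fibers $X_t\supset C_t$. For small $t\ne0$ the surface $X_t$ is normal. Let $L$ be the link of $\sigma(t)$ in $X_t$, and let $L_0\cong\partial X_t$ be the link of $X_0$. Let $W\subset X_t$ be the cobordism from $L$ to $L_0$. We speak of the \emph{quotient case} if $\cC=\emptyset$ and $X_t,\sigma(t)$ is a quotient singularity or is smooth.

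\begin{Thm}\label{ThmSurf}
Suppose that $H_*(W,L;\Z)=0$ and $\chi(W\sm\cC)=0$. In the quotient case, suppose also that $X_0$ is normal. Then the pairs $(X_t\sm\sigma,\,C_t\sm\sigma)$ and $(X_0\sm o,\,C_0\sm o)$ are diffeomorphic.
\end{Thm}

\begin{Remark}
The normality hypothesis will be automatic for nonlinear sections. We use the theory of log canonical (lc), dlt and plt pairs from \cite{KM}. For semistable reduction, and for the existence of dlt minimal models and lc models of threefolds over an analytic germ, see \cite{EH1,EH2,Fu1,Fu2}.
\end{Remark}

\subsection{Three Lemmas}
Suppose that a Milnor fiber $M$ is a normal surface. It has no homology above degree $2$. The map $H_1(\partial M)\to H_1(M)$ is onto, by (M1) for the smooth part and by normality. Therefore
\begin{equation}\label{EqMil}
 \chi(M)=1+b_2(M)\qquad\text{if $\partial M$ is a rational homology sphere.}
\end{equation}

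The first lemma follows Elkik's argument \cite{El}.

\begin{Lemma}\label{LemRat}
Let $Z$ be a normal germ and $T\subset Z$ a Cartier divisor which is regular in codimension one. If the normalization $T^\nu$ has rational singularities, then $Z$ has rational singularities and $T$ is normal.
\end{Lemma}

\begin{proof}
The sheaf $\omega_Z(T)/\omega_Z$ has no embedded points, so the residue embeds it in $\omega_{T^\nu}$. Let $\pi\colon Y\to Z$ be a resolution on which the strict transform $\tilde T$ is smooth. By Grauert--Riemenschneider vanishing, $\pi_*\omega_Y(\tilde T)$ maps onto $\pi_*\omega_{\tilde T}=\omega_{T^\nu}$. Hence $\omega_Z(T)/\omega_Z=\omega_{T^\nu}$, which is Cohen--Macaulay. Then $\omega_Z$ is Cohen--Macaulay, and so is its dual $\cO_Z$. Serre's criterion shows that $T$ is normal. Finally, the total space of a deformation of a rational singularity is rational \cite{El}.
\end{proof}

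\begin{Lemma}\label{LemPure}
Suppose that $H_*(W,L;R)=0$, where $R=\Z$ or $\Q$.
\begin{enumerate}
\item The inclusions of $L$ and $L_0$ in $\cX\sm\sigma$ are $R$--homology equivalences.
\item If $\cX$ has rational singularities, every Weil divisor on $\cX$ is $\Q$--Cartier.
\item Let $\pi\colon\cY\to\cX$ be projective and an isomorphism off $\sigma$, with $\cY$ normal. Unless $\pi$ is an isomorphism, $\pi^{-1}(o)$ lies in the union of the exceptional divisors.
\end{enumerate}
\end{Lemma}

\begin{proof}
The space $\cX\sm\sigma$ retracts to the union of $L_0\times\Delta$ and a bundle over $\partial\Delta$ with fiber $W$. Hence
\[
 H^j(\cX\sm\sigma,W)\cong H^{j-1}(W,L_0)\cong H_{5-j}(W,L)=0,
\]
which gives (1).

Let $\tilde\cX\to\cX$ be a resolution, an isomorphism off $\sigma$, on which the preimage of $\sigma$ is a divisor. A line bundle on $\tilde\cX$ has torsion Chern class on $L$, because the intersection form of a resolution of $X_t,\sigma(t)$ is nondegenerate. By (1), its rational Chern class vanishes on $\cX\sm\sigma$. So this class is that of an exceptional $\Q$--divisor. If $\cX$ is rational, then $H^1(\tilde\cX,\cO)=0$, and (2) follows from the exponential sequence.

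For (3), choose $\tilde\cX$ with a morphism $\rho$ to $\cY$, and let $A$ be $\pi$--ample. Then $\rho^*A\equiv-E$ with $E\ne0$ exceptional over $\cX$. By the negativity lemma \cite[3.39]{KM}, $E$ is effective and contains the whole fiber over $o$. Suppose that $p\in\pi^{-1}(o)$ lies on no $\pi$--exceptional divisor. Over a neighborhood of $p$, the divisor $E$ is $\rho$--exceptional and numerically $\rho$--trivial. So it is zero there, a contradiction.
\end{proof}

\begin{Lemma}\label{LemLoc}
Let $\cZ,p$ be a normal threefold germ with a function $t$ whose divisor $Z_0$ is reduced. Let $\cD\ni p$ be a reduced divisor such that $(\cZ,\cD+Z_0)$ is lc and $\cZ\sm\cD$ is smooth over $\Delta$. Then the Milnor fiber $M$ of $t$ satisfies $\chi(M\sm\cD)\ge0$. If equality holds, there is a holomorphic vector field $\xi$ tangent to $\cD$ with $\xi(t)=1$.
\end{Lemma}

\begin{proof}
We may pass to finite Galois covers which are unramified in codimension one. They are unramified off $\cD$, so they preserve the hypotheses and multiply $\chi(M\sm\cD)$ by the degree. Vector fields descend by averaging. So assume that $K_{\cZ}+\cD$ is Cartier.

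We use the classification of lc surface pairs \cite[4.15]{KM}. Since $Z_0$ is Cartier, it shows that $\cD+Z_0$ has simple normal crossings at general points of $D_0=\cD\cap Z_0$. Thus $Z_0$ is regular in codimension one. It is also connected in codimension one, so it is irreducible. By adjunction $(Z_0^\nu,D_0)$ is lc, so $Z_0^\nu$ is a quotient singularity. By Lemma \ref{LemRat}, $Z_0$ is normal and $\cZ$ is rational. Since $\cO(-\cD)\cong\omega_{\cZ}$, the divisor $\cD$ is Cohen--Macaulay and $D_0$ is reduced.

As $K_{Z_0}+D_0$ is Cartier, the classification leaves two possibilities. In the first, $Z_0$ and $D_0$ are smooth, and everything is clear. In the second, $Z_0$ is a cyclic quotient of $\C^2$ and $D_0$ is the image of the two axes, which is a node. Then $\cD\cong\{uv=a(t)\}$, and \eqref{EqMil} gives
\[
 \chi(M\sm\cD)=b_2(M)+b_1(M\cap\cD)\ge0 .
\]

Suppose that equality holds. Then $a=0$, so $\cD$ has two components $\cD_1,\cD_2$ meeting along a section. By the same classification, the fibers of $t$ are smooth off this section. Since $M$ is $\Q$--acyclic, Lemma \ref{LemPure}(2) applies to $\cZ$ and shows that the $\cD_i$ are $\Q$--Cartier. Pass to a cover on which they are Cartier. There each branch of $D_0$ is a smooth Cartier divisor on $Z_0$. Hence $Z_0$ and $\cZ$ are smooth, $\cD+Z_0$ has simple normal crossings, and $\xi$ exists.
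\end{proof}

\subsection{Proof of Theorem \ref{ThmSurf} Outside the Quotient Case}
The statement is unaffected by a base change $t\mapsto t^e$. So we may choose a projective semistable log resolution of $(\cX,\cC)$ which is an isomorphism off $\sigma$. On it, let $\cD$ be the sum of the strict transform of $\cC$ and all exceptional divisors which dominate $\Delta$. We use the same letter for the transform of $\cD$ on other models.

Let $(\cY,\cD+Y_0)$ be a $\Q$--factorial dlt minimal model over $\cX$, and let $(\cZ,\cD+Z_0)$ be the lc model. Here $Y_0$ and $Z_0$ are the special fibers. Write $Y_0=T_0+T_1+\dots+T_q$, where $T_0$ is the transform of $X_0$ and the other $T_i$ are projective. Let $\Gamma_i$ be the intersection of $T_i$ with the other components of $\cD+Y_0$.

\smallskip\noindent\emph{Step 1: the surfaces $T_1,\dots,T_q$ are contracted in $\cZ$.}
This step follows the idea of \cite{OA}. We have $\cD\ne0$ on $\cY$, since otherwise we would be in the quotient case. Hence $Y_t\sm\cD=X_t\sm(C_t\cup\sigma)$, which has Euler characteristic $0$. By Lemma \ref{LemPure}(3), $T_0\sm\Gamma_0=X_0\sm(C_0\cup o)$, which also has Euler characteristic $0$. Let $M_p$ be the Milnor fiber of $t$ at $p\in Y_0$. Proper base change for nearby cycles gives
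\begin{equation}\label{EqInt}
 0=\chi(Y_t\sm\cD)=\int_{Y_0}\chi(M_p\sm\cD)\,d\chi .
\end{equation}

The integrand vanishes on each $\Gamma_i$. Indeed, where three components of $\cD+Y_0$ meet, the dlt pair has simple normal crossings. Where exactly two meet, take a local cover, unramified in codimension one, on which both are Cartier. By plt adjunction they meet in a smooth reduced curve, so the cover is smooth and they cross normally. In both cases $M_p\sm\cD$ has a finite unramified cover which is homotopy equivalent to a torus of positive dimension.

At a point of $T_i\sm\Gamma_i$, the surface $T_i$ has at most a quotient singularity. There the integrand is at least $1$ by \eqref{EqMil}, and it equals $1$ outside a finite set. Thus $\sum_{i\ge1}\chi(T_i\sm\Gamma_i)\le0$.

On the other hand, for $i\ge1$ the divisor $K_{\cY}+\cD+Y_0$ restricts to $K_{T_i}+\Gamma_i$, which is therefore nef. Langer's inequality \cite{La} bounds its square by three times the orbifold Euler number of $T_i\sm\Gamma_i$. That number is at most the ordinary Euler characteristic, so
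\[
 0\le(K_{T_i}+\Gamma_i)^2\le3\chi(T_i\sm\Gamma_i).
\]
All of these squares must vanish, which proves Step 1.

\smallskip\noindent\emph{Step 2: we may assume that $\cD\ne0$ on $\cZ$.}
Otherwise $\cC=\emptyset$, and $\cZ=\cX$ by Lemma \ref{LemPure}(3). Then $K_{\cY}+\cD+Y_0$ is the pullback of $K_{\cX}+X_0$. In this case we replace $\cZ$ by the lc model of $(\cY,\frac12\cD+Y_0)$ over $\cX$.

The new pair $(\cZ,\cD+Z_0)$ is crepant over $(\cX,X_0)$, so it is lc. Also $-\cD$ is relatively ample. Hence all contracted curves lie in $\cD$, and no component of $Z_0$ is exceptional. If $\cD$ were still zero, then $\cZ=\cX$ again. The components of $\cD$ on $\cY$ would then have discrepancy at least $-\frac12$ over $(\cX,X_0)$, whereas they have discrepancy $-1$.

\smallskip\noindent\emph{Step 3: conclusion.}
Now $(\cZ,\cD+Z_0)$ is lc, $\cD\neq0$, and every exceptional divisor lies in $\cD$. By Lemma \ref{LemPure}(3), $\cZ\sm\cD=\cX\sm(\cC\cup\sigma)$, which is smooth over $\Delta$. Apply \eqref{EqInt} to $\cZ$. The complement of $\cD$ contributes $0$. On $\cD\cap Z_0$ the integrand vanishes outside a finite set, and it is nonnegative by Lemma \ref{LemLoc}. So it vanishes at every point of $\cD\cap Z_0$.

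Lemma \ref{LemLoc} now gives local holomorphic lifts of $\partial/\partial t$ tangent to $\cD$. Patch them by a partition of unity, using a smooth lift tangent to $\cC$ and to $|x|=\eps$ near the outer boundary. The flow identifies the fibers of $\cZ$ and preserves each component of $\cD$. Removing the preimage of $\sigma$ gives the required diffeomorphism.\qed

\subsection{Proof of Theorem \ref{ThmSurf} in the Quotient Case}
We begin with an observation about any such family in which $X_t$ has a quotient singularity, $b_2(X_t)=0$, and $L_0$ is a rational homology sphere.
\begin{itemize}
\item[($*$)] If $\omega_t$ is a holomorphic relative $2$--form on $\cX\sm\sigma$, then $\omega_0$ is square integrable on $X_0\sm o$.
\end{itemize}
Indeed, for $t\ne0$ the form $\omega_t$ extends over the orbifold $X_t$ and is exact. By Stokes' theorem,
\[
 \int_{X_t}\omega_t\wedge\overline\omega_t=\int_{\partial X_t}\alpha_t\wedge\overline\omega_t ,
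\]
where $\alpha_t$ is any primitive of $\omega_t|\partial X_t$. These primitives can be chosen continuously up to $t=0$. So the integrals are bounded, and ($*$) follows from Fatou's lemma.

Since $X_0$ is normal, $\cX$ is Cohen--Macaulay, and every holomorphic $2$--form on $X_0\sm o$ extends to a relative form. By ($*$) and Laufer's criterion \cite{Lau}, $X_0$ is rational. Lemmas \ref{LemRat} and \ref{LemPure} then show that $K_{\cX}$ is $\Q$--Cartier.

Next we show that every connected abelian cover of $L_0$ is a rational homology sphere. We use four results.
\begin{enumerate}
\item The link of a rational surface singularity has $HF_{\mathrm{red}}=0$ \cite{Ne}.
\item The Heegaard Floer correction terms $d(\mathfrak s)$ are invariant under $\mathrm{spin}^c$ homology cobordism \cite{OS}.
\item On a rational homology sphere, $\chi(HF_{\mathrm{red}}(\mathfrak s))-\frac12d(\mathfrak s)+\tau(\mathfrak s)$ is independent of the $\mathrm{spin}^c$ structure $\mathfrak s$, where $\tau$ is Turaev's torsion function \cite{Ru}.
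\item The Fourier transform of $\tau$ at a nontrivial character of $H_1$ is nonzero exactly when the corresponding local system is acyclic \cite{Tu}.
\end{enumerate}
The integral homology cobordism $W$ identifies the first homology groups and the $\mathrm{spin}^c$ structures of $L$ and $L_0$. By (1)--(3), their torsion functions differ by a constant. As $\pi_1(L)$ is finite, all nontrivial rank one local systems on $L$ are acyclic. By (4) the same holds on $L_0$, which proves the assertion.

Let $\cX'\to\cX$ be the cyclic index one cover of $K_{\cX}$. By Lemma \ref{LemPure}(1) it is connected over both $L$ and $L_0$. So $\sigma$ lifts to a section, along which $X'_t$ has a quotient singularity. We have $\chi(X'_t)=1$ because $\chi(W)=0$, and so $b_2(X'_t)=0$ by \eqref{EqMil}. Apply ($*$) to a generator of $\omega_{\cX'}$. We obtain a nowhere vanishing square integrable $2$--form on the punctured special fiber. Hence the normalization of $X'_0$ is smooth or a rational double point, and $X'_0$ is normal by Lemma \ref{LemRat}.

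Since $b_2(X'_t)=0$, the family $\cX'$ is a $\mu$--constant deformation of $X'_0$. Such a deformation of a rational double point is analytically trivial. Averaging over the covering group gives a holomorphic lift of $\partial/\partial t$ to $\cX$ tangent to $\sigma$. We conclude as in Step 3.\qed

\section{Engulfing and Topological Triviality}\label{S:engulf}

Until the last paragraph of this section, the family is good and all $\chi_S(f_t)$ are constant.

\subsection{Strata of Dimension Two}
\begin{Lemma}\label{LemTwo}
Suppose that $k(S)=2$ and $H_*(W_S,L_S;\Z)=0$. Let $X_t$ be the normalization of the closure of $f_t^{-1}(S)$ in $B$, and let $C_t$ be the preimage of the lower strata. After removal of the point over $0$, the pair $(X_t,C_t)$ is diffeomorphic to $(L_0,K)\times(0,1]$. Here $K$ is a possibly empty link in a closed $3$--manifold $L_0$.
\end{Lemma}

\begin{proof}
Let $\nu\colon\tilde S\to\overline S$ be the normalization. Over a stratum $S'$ of codimension one in $\overline S$, the space $\tilde S$ is smooth and $\nu^{-1}(S')_{\mathrm{red}}\to S'$ is unramified. This is a standard consequence of Whitney regularity. Locally, a retraction onto $S'$ and a function $z$ cutting out $S'$ in $\overline S$ form a finite map. By Thom's condition \cite{BMM} it is branched only over $z=0$, so each branch is normalized by extracting a root of $z$.

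Consider
\[
 \cX^\flat=\{(x,t,y)\in B\times\Delta\times\tilde S:\ f_t(x)=\nu(y)\}.
\]
By Proposition \ref{PropCob}(1), a point with $x\ne0$ lies over $S$ or over such a stratum $S'$. By transversality, $\cX^\flat$ and the preimages of the $S'$ are smooth over $\Delta$ off $x=0$. Let $\cX$ be the normalization of $\cX^\flat$, and let $\cC$ be the closure of these preimages.

Since $L_S$ is connected, $\{x=0\}\subset\cX$ is a section. By Proposition \ref{PropCob}(2), $W\cap\cC$ consists of annuli joining the two boundaries. Since $W\sm\cC=W_S$, we get $\chi(W\sm\cC)=0$, and the Thom isomorphism gives $H_*(W,L;\Z)=0$. The lemma will follow from Theorem \ref{ThmSurf} once we show that $X_0$ is normal in the quotient case.

In that case fix $t\ne0$. Let $Z^j$ be the germ defined in $\C^n\times\tilde S$ by the first $j$ components of $f_t(x)-\nu(y)$. The germ $Z^N$ is a surface which is smooth off the origin. So each $Z^j$ has pure dimension $N-j+2$, and its singular locus has dimension at most $N-j$. The normalization of $Z^N$ is a quotient singularity. Lemma \ref{LemRat} and descending induction show that the normalization of each $Z^j$ is rational. In particular, $Z^0=\C^n\times\tilde S$ is Cohen--Macaulay. Therefore $\cX^\flat$ and its special fiber are Cohen--Macaulay, and hence normal.
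\end{proof}

\subsection{Compressing One Fiber}
Fix $t\in\Delta$ and $b\in(\eps/2,\eps)$. Stratify $\Omega=\{|x|<b\}$ by $\{0\}$ and the sets $f_t^{-1}(S)\sm0$. A \emph{move} is a stratum preserving isotopy of $\Omega$ with compact support in $\Omega\sm0$.

Every compactly supported isotopy of a stratum of positive dimension extends to a move which fixes the lower strata. Indeed, near the support, a neighborhood of the stratum is the mapping cylinder of a stratified fiber bundle \cite{Ma}. One lifts the isotopy to this bundle and damps it along the cylinder.

\begin{Proposition}\label{PropComp}
Every compact subset of $\Omega$ can be carried by a move into any given neighborhood of $0$.
\end{Proposition}

\begin{proof}
For $t=0$ this follows from the conic structure, so let $t\ne0$. Let $X^k$ be the union of the strata of $\Omega$ of complex dimension at most $k$. We prove the statement for compact subsets of $X^k$ by induction. The cases $k\le1$ follow from Proposition \ref{PropCob}(1),(2).

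Let $k\ge2$ and $R=X^k\sm X^{k-1}$. Let $B_a$ be the closed ball of radius $a\in(\eps/2,b)$. We may assume that the given neighborhood is the interior of a Milnor ball $B'$. By induction there is a move $\theta$ such that $U=\theta^{-1}(\operatorname{int}B')$ contains $X^{k-1}\cap B_a$, or any larger compact subset of $X^{k-1}$ that we prescribe. It suffices to carry $R\cap B_a$ into $U$ by a compactly supported isotopy of $R$.

\smallskip\noindent\emph{Handles.}
Let $u$ be a tuple of holomorphic functions defining $X^{k-1}$, and put
\[
 R_\eta=R\cap B_a\cap\{|u|\le\eta\}.
\]
Choose $\eta$ so small that $R_\eta\subset U$, and that $|u|$ has no critical values in $(0,\eta]$ on $R\cap B_a$ or on its boundary.

We claim that $R\cap B_a$ is obtained from $R_\eta$ by attaching finitely many handles of index at most $k$. Approximate $|u|^2$ on the remaining compact region by a strictly plurisubharmonic Morse function $\psi$. Its interior critical points have index at most $k$. A boundary critical point contributes a handle only if $d\psi=-c\,d|x|^2$ with $c>0$. Its Hessian is then the restriction of that of $\psi+c|x|^2$, so again the index is at most $k$. This proves the claim.

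Let $B''$ be a ball about $0$ which is fixed by $\theta$ and satisfies $R\cap B''\subset R_\eta$. With any local coefficients, the composite
\[
 H^j(R,R\cap U)\to H^j(R,R_\eta)\to H^j(R,R\cap B'')
\]
is an isomorphism. The middle group vanishes for $j>k$. Hence, for each $S$ with $k(S)=k$,
\begin{equation}\label{EqTop}
 H^j(W_S,L_S)=0\qquad\text{for $j>k$ and all local coefficients.}
\end{equation}

\smallskip\noindent\emph{The case $k=2$.}
By \eqref{EqTop} and Proposition \ref{PropCob}, the integral homology of $(W_S,L_S)$ is free, lies in degree $2$, and has rank $0$. So Lemma \ref{LemTwo} applies, and each component of $R$ has the form $(L_0\sm K)\times(0,1)$.

Its part in $B_a$ lies in $L_0\times(0,a']$ for some $a'<1$. Choose $\theta$ so that $U$ also contains the image of $K\times(0,a']$. The preimage of $U$ then contains $L_0\times(0,s]$ and $K^+\times(0,a']$, for some $s>0$ and some neighborhood $K^+$ of $K$. A downward flow along the second factor, cut off near $K$ and near both ends, is the required isotopy.

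\smallskip\noindent\emph{The case $k\ge3$.}
Let $\pi=\pi_1(W_S)$. By \eqref{EqTop} and Proposition \ref{PropCob}, the $\Z\pi$--chain complex of $(W_S,L_S)$ is equivalent to a single stably free module $Q$ of rank $0$, placed in degree $k$. Thus $Q\oplus(\Z\pi)^e\cong(\Z\pi)^e$ for some $e$. A one-sided inverse of a square matrix over $\Z\pi$ is two-sided, by Kaplansky's theorem \cite{Ka}. So $Q=0$. Hence $L_S\to W_S$ is a homotopy equivalence, and so is $R\cap U\to R$.

Triangulate $R$. The cores of the handles, prolonged through the collar $R_\eta$, give a closed polyhedron $\Pi\subset R$ of dimension at most $k$. The set $\Pi\sm U$ is compact, and $R\cap B_a$ collapses to $\Pi\cup R_{\eta'}$ for arbitrarily small $\eta'$.

Stallings' engulfing theorem \cite{St} applies, because $(R,R\cap U)$ is $k$--connected and $k\le\dim_{\mathbb R}R-3$. It gives a compactly supported isotopy of $R$ which stretches $R\cap U$ over $\Pi$. Since the support is compact, the stretched set still contains $R_{\eta'}$ for small $\eta'$. Following the collapse in reverse stretches it over $R\cap B_a$. The inverse isotopy is the one we need.
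\end{proof}

\subsection{Assembling the Trivialization}
We adapt the bundle argument of Kirby and Siebenmann \cite[Essay II]{KS} and Brown's monotone union argument \cite{Br}. Put $E=(B\sm0)\times\Delta$ and fix radii $\eps/2<r_0<r_1<r_2<r_3<\eps$. A \emph{push} is a homeomorphism of $E$ which preserves $t$ and the strata and has compact support in $\{0<|x|<\eps\}$.

\begin{Lemma}\label{LemPush}
For every $s>0$ there is a push which carries $\{|x|\le r_0\}$ into $\{|x|<s\}$.
\end{Lemma}

\begin{proof}
Put $s_3=s$, and perform the following construction for $i=3,2,1$ in turn. For each $t_0\in\Delta$, Proposition \ref{PropComp} gives a move, supported in $|x|<r_i$, which carries $\{|x|\le r_{i-1}\}$ into $\{|x|<s_i\}$. Since the family is good, Thom's isotopy lemma on a compact shell extends it to a continuous family of such moves for $t$ near $t_0$. Finitely many of these neighborhoods form a cover $\mathcal U_i$ of $\Delta$. Choose $s_{i-1}<s_i$ so that the corresponding moves all fix $\{|x|<s_{i-1}\}$.

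Cover $\Delta$ by closed hexagons of three colors, with hexagons of the same color disjoint. Take them so small that each lies in a member of each $\mathcal U_i$. Over a hexagon of color $i$, use the family of moves belonging to $\mathcal U_i$. Cut it off in a small neighborhood of the hexagon by means of the isotopy parameter. This gives a push $\theta_i$ for each color.

Over a hexagon of color $i$, the pushes preceding $\theta_i$ keep $\{|x|\le r_0\}$ inside $\{|x|\le r_{i-1}\}$. Then $\theta_i$ carries it into $\{|x|<s_i\}$, which the later pushes fix. So $\theta_3\theta_2\theta_1$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGen}]
By Thom's isotopy lemma, $A=\{|x|>r_0\}\subset E$ is the stratified product of the link of $f_0$ with $(r_0,\eps]\times\Delta$. Let $K\subset E$ and $A'\subset A$ be compact. By Lemma \ref{LemPush} there is a push $h$ with $h(A)\supset A\cup K$. We can also arrange that $h$ is the identity on $A'$. To do so, take a radial push $\rho$, supported in $A$, which carries $A'$ into an outer collar fixed by $h$. Then replace $h$ by $\rho^{-1}h\rho$, which does not change $h(A)$.

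Inductively choose compact exhaustions $K_j$ of $E$ and $A_j$ of $A$, and pushes $h_j$, such that:
\begin{itemize}
\item $K_j$ contains the supports of $h_1,\dots,h_{j-1}$;
\item $h_j$ is the identity on $A_j$, and $h_j(A_{j+1})\supset K_j$.
\end{itemize}
The maps $h_1\cdots h_i$ with $i\ge j$ agree on $A_{j+1}$, and they carry it onto a set containing $K_j$. So they converge to a homeomorphism $A\to E$ which preserves $t$ and the strata. Hence $E$ is a stratified product over $\Delta$. We normalize the product structure to be the identity at $t=0$. Since $\Delta$ is compact, this homeomorphism and its inverse extend continuously by the identity over $\{0\}\times\Delta$. Thus the family is topologically trivial.

Conversely, suppose that a good family is trivialized by $\varphi_t$. Put $S_t=f_t^{-1}(S)\sm0$. Choose Milnor balls for $f_0$ such that $\varphi_t(B_1)\subset B_2\subset\varphi_t(B_3)\subset B$ for small $t$. After intersection with $S_t$, any two consecutive inclusions compose to a homotopy equivalence. So each inclusion is a homotopy equivalence. In the same way we interleave the Milnor balls of $f_t$ with the images under $\varphi_t$ of smaller balls. It follows that $L_S\to W_S$ is a homotopy equivalence, and \eqref{EqGlue} gives $\chi_S(f_t)=\chi_S(f_0)$.
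\end{proof}

\section{Matrix Singularities}\label{S:mat}

\subsection{Control by a Single Singular Milnor Number}
Let $\cV=\{H=0\}\subset D$ be a reduced hypersurface through $0$ whose complement $U$ is a stratum. Write $\iota\colon U\to D$ for the inclusion.

\begin{Thm}\label{ThmOne}
Suppose that:
\begin{enumerate}
\item[(i)] every conormal covector of a stratum is a limit of multiples of $dH$ at points of $U$;
\item[(ii)] the closure of every stratum is the support of a composition factor of the perverse sheaf $R\iota_*\mathcal L[N]$, for some rank one local system $\mathcal L$ on $U$.
\end{enumerate}
Then a family is topologically trivial if and only if $\mu_{\cV}(f_t)$ is constant. Either condition implies that the family is good.
\end{Thm}

\begin{proof}
By Siersma's theorem (\cite{Si}; see also \cite{DM}), for a stabilization $g$ of $f$ the function $H\circ g$ has exactly $\mu_{\cV}(f)$ critical points in $B\sm g^{-1}(\cV)$, counted with multiplicity. Also $\chi_U(f)=(-1)^n\mu_{\cV}(f)$.

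Suppose that $f_t$ is not transverse at $x$. Then some conormal covector $\xi\ne0$ satisfies $\xi\circ df_t(x)=0$. By (i) there is a point $y\in U$ near $f_t(x)$ at which a multiple of $dH$ is near $\xi$. So a small affine perturbation $g$ of $f_t$ has $g(x)=y$ and $d(H\circ g)(x)=0$. A small quadratic perturbation makes this critical point nondegenerate, and a generic small translation then makes $g$ transverse. We have shown:
\begin{itemize}
\item[($**$)] There are transverse maps $g$ arbitrarily close to $f_t$ for which $H\circ g$ has a critical point off $g^{-1}(\cV)$ arbitrarily close to $x$.
\end{itemize}
In particular, the germ of $f_t$ at $x$ has positive singular Milnor number.

\smallskip\noindent\emph{Constancy implies triviality.}
If $\mu_{\cV}(f_t)=\mu_{\cV}(f_0)$, then all critical points of $H\circ g$ off $g^{-1}(\cV)$ lie in $B'$. By ($**$) the family is good.

Apply Lemma \ref{LemLef}(3) to $f_0$ and to $f_t$, and use Lemma \ref{LemLef}(4). For every $\cS$--constructible perverse sheaf $P$, the cohomology $H^*(B,B';g^*P)$ is then concentrated in degree $n-N$. So its dimension $e(P)$ is additive in exact sequences. Writing $\chi(P_S)$ for the Euler characteristic of the stalk on $S$, we have
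\begin{equation}\label{EqDrop}
 (-1)^{n-N}e(P)=\sum_S\chi(P_S)\,\big(\chi_S(f_0)-\chi_S(f_t)\big).
\end{equation}

For $P=R\iota_*\mathcal L[N]$ the stalks along $\cV$ have Euler characteristic $0$. Hence $e(P)=\mu_{\cV}(f_0)-\mu_{\cV}(f_t)=0$. Since $e\ge0$, it vanishes on every composition factor of $P$. A simple perverse sheaf with support $\overline S$ has nonzero stalk Euler characteristic on $S$. By (ii), \eqref{EqDrop} and induction on $\dim S$, all $\chi_S(f_t)$ are constant. Theorem \ref{ThmGen} now applies.

\smallskip\noindent\emph{Triviality implies constancy.}
By Theorem \ref{ThmGen} it suffices to show that a topologically trivial family is good. Suppose that $f_t$ is not transverse at $x\ne0$, and let $S$ be the stratum containing $y=f_t(x)$. The map $f_0$ meets $S$ transversely at $\varphi_t^{-1}(x)$. So $k(S)\ge0$, and the Milnor fiber of $H\circ f_0$ at that point has the homotopy type of the Milnor fiber $F_y$ of $H$ at $y$.

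Off $f_0^{-1}(\cV)$, the maps $H\circ f_t\circ\varphi_t$ form a homotopy with values in $\C^*$. So $\varphi_t$ identifies the infinite cyclic covers of the local complements. Hence the Milnor fiber $F_x$ of $H\circ f_t$ at $x$ satisfies $\chi(F_x)=\chi(F_y)$.

Now let $g$ stabilize the germ of $f_t$ at $x$ on a ball $B_x$. The stalk at $y$ of a perverse sheaf $P$ lies in degrees at most $-\dim S\le n-N$. By Lemma \ref{LemLef}(3),(4), the cone of $P_y\to R\Gamma(B_x;g^*P)$ is concentrated in degree $n-N$. Its dimension $c(P)$ is therefore additive in exact sequences.

The perverse sheaf $\psi_H\C[N-1]$ of nearby cycles contains $\C_{\cV}[N-1]$. The number $c(\C_{\cV}[N-1])$ is the singular Milnor number at $x$, which is positive. Nearby cycles commute with the transverse pullback by $g$, and the general fiber of $H\circ g$ in $B_x$ is $F_x$. Thus
\[
 (-1)^{n-1}\big(\chi(F_x)-\chi(F_y)\big)=c\big(\psi_H\C[N-1]\big)>0,
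\]
a contradiction.
\end{proof}

\subsection{Symmetric, General and Skew-Symmetric Matrices}
\begin{proof}[Proof of Theorem \ref{ThmMat}]
We verify the hypotheses of Theorem \ref{ThmOne}, with $H$ the determinant or Pfaffian. Under the trace pairing, $dH$ at an invertible matrix $A$ is a nonzero multiple of $A^{-1}$. By equivariance it suffices to check (i) at a block diagonal matrix $A_0\oplus0$ with $A_0$ invertible. The conormal covectors there are the matrices $0\oplus C$, and those with $C$ invertible are dense. For these,
\[
 0\oplus C=\lim_{s\to0}\,s\,(A_0\oplus sC^{-1})^{-1},
\]
which proves (i).

By Raicu \cite{Ra}, every rank locus is the support of a composition factor of the $D$--module $\C[\cM][H^{-1}]$, or in the symmetric case of this module or of $\C[\cM][H^{-1}]\,H^{1/2}$. The Riemann--Hilbert correspondence gives (ii).
\end{proof}

\subsection{$2\times3$ Cohen--Macaulay Singularities}
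Theorem \ref{ThmGen} applies to the rank stratification of rectangular matrices of any size. For the two cases computed in \cite{DP} it takes the following form.

\begin{Corollary}
A good family of $2\times3$ Cohen--Macaulay surface singularities in $\C^4$ is topologically trivial if and only if the Milnor number is constant. A good family of $2\times3$ Cohen--Macaulay 3--fold singularities in $\C^5$ is topologically trivial if and only if the difference $b_3-b_2$ of the Betti numbers of the Milnor fiber is constant.
\end{Corollary}

\begin{proof}
A stabilization misses the zero matrix. So all $\chi_S$ are determined by the Euler characteristic of the Milnor fiber, which is $1+\mu$, respectively $1+b_2-b_3$ \cite{DP}.
\end{proof}

\subsection{Other Hypersurfaces}
Theorem \ref{ThmOne} is false without some hypothesis on $\cV$.

\begin{Example}
Let $H=b^2f-2bce+c^2d$ on $\C^5$. Up to sign, this is the cubic $\mathcal Q_a$ of \cite{DP}. Stratify its singular locus $b=c=0$ by the rank of
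$\left(\begin{smallmatrix}d&e\\e&f\end{smallmatrix}\right)$, and consider the family
\[
 (b,c,d,e,u,v)\longmapsto(b,\,c,\,d,\,e,\,-d+u^2+v^3+tv^2).
\]
It is good, since $d+f$ is a submersion on every stratum other than $\{0\}$. We can stabilize by adding a constant to the last component. The derivatives of the composite function in $d$ and $e$ are $c^2-b^2$ and $-2bc$. They vanish together only over $\cV$, so $\mu_{\cV}=0$ for all $t$. However, the preimage of $\{0\}$ changes from a cusp to a node, so the family is not topologically trivial.
\end{Example}

\begin{Remark}
For the $H$--holonomic free divisors used in \cite{DP}, Theorem \ref{ThmGen} applies, but we do not know whether condition (ii) always holds. This leaves the following.

\smallskip\noindent\textbf{Question.}
\emph{Is every family of almost free divisors, based on an $H$--holonomic free divisor and having constant singular Milnor number, topologically trivial?}
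\end{Remark}

\end{document}
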